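\documentclass[12pt]{article}
\usepackage{a4,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\TF}{{\rm TF}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{THE SCOTT CORRECTION FOR ARBITRARY MOLECULES WITH THE OPTIMAL ERROR TERM}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Semiclassical estimates of eigenvalue sums usually start from a length scale on which the potential is smooth. For a molecule this scale is the distance to the nearest nucleus, and close to a nucleus one compares with hydrogen. Both steps need information about the positions of the nuclei. In this paper we give a method which needs none. It yields the second term of the ground state energy for all molecules, with the best possible uniform error.

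Let $Z$ be the sum of the nuclear charges $Z_j$. Lieb and Simon \cite{LS} proved that Thomas-Fermi theory gives the leading term of the energy, of order $Z^{7/3}$. The second term, $\frac12\sum_jZ_j^2$, goes back to Scott \cite{Scott}. It was established for atoms by Hughes \cite{Hughes} and by Siedentop and Weikard \cite{SW}, for ions by Bach \cite{Bach}, and for molecules by Ivrii and Sigal \cite{IS}. Balodis \cite{Bal} obtained a version for bulk matter, and Fefferman and Seco \cite{FS} derived the third term for atoms. A survey is given in \cite{FMS}.

Our starting point is the theorem of Solovej and Spitzer \cite{SS}. It gives the Scott correction with error $O(Z^{2-1/30})$ for neutral molecules with a fixed number of nuclei, fixed ratios $Z_j/Z$, and minimal nuclear distance $d_{\min}\ge r_0Z^{-1/3}$. The sharpest result we know for a fixed number of nuclei is due to Ivrii \cite{Ivrii}. His error is $O(Z^{5/3}+Z^{3/2}d_{\min}^{-1/2})$, and for $d_{\min}\gg Z^{-1/3}$ he also obtains the third term. This error is as large as the Scott correction when $d_{\min}$ is of order $1/Z$. At that distance the expression $\frac12\sum_jZ_j^2$ itself has to be changed.

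To state our results, we call
\[
 V(x)=\sum_{j=1}^M\frac{Z_j}{|x-R_j|},\qquad Z_j>0,\quad R_j\in\R^3,\quad Z=\sum_{j=1}^MZ_j,
\]
a \emph{Coulomb potential of charge $Z$}. Let $E(N,V)$ be the bottom of the spectrum of
\[
 H(N,V)=\sum_{i=1}^N\left(-\tfrac12\Delta_i-V(x_i)\right)+\sum_{i<j}\frac1{|x_i-x_j|}
\]
on $\bigwedge^NL^2(\R^3;\C^2)$, and let $E^\TF(N,V)$ be the Thomas-Fermi energy (see Sect.~\ref{sec:tf}). We write $t_-=\min\{t,0\}$ and $t_+=\max\{t,0\}$, and put
\begin{equation}\label{eq:RS}
 \cR(W)=\Tr[-\Delta-W]_-+\frac1{15\pi^2}\int W_+^{5/2},\qquad
 \cS(V)=\lim_{\nu\downarrow0}\cR(V-\nu).
\end{equation}
Thus $\cR(W)$ is the sum of the negative eigenvalues minus its phase space approximation. The Scott term of the molecule is $\cS(2V)$, where the factor $2$ accounts for mass and spin.

\begin{thm}[Scott correction]\label{thm:main}
There is a universal constant $C$ such that, for every Coulomb potential $V$ of charge $Z$ and every integer $1\le N\le3Z$,
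\[
 \left|E(N,V)-E^\TF(N,V)-\cS(2V)\right|\le CZ^2N^{-2/9}.
\]
In particular, the error for a neutral molecule is at most $CZ^{16/9}$, whatever the number, the charges and the positions of the nuclei.
\end{thm}

If all $Z_j\ge1$, the condition $N\le3Z$ is no restriction. By Lieb's ionization bound \cite{Lieb84}, further electrons do not change the energy.

The term $\cS(2V)$ does not involve the electronic repulsion. It interpolates between separated atoms and the united atom.

\begin{thm}[The Scott term]\label{thm:S}
The limit in (\ref{eq:RS}) exists, and $|\cS(2V)|\le CZ^2$. If $d_{\min}$ and $d_{\max}$ are the smallest and the largest nuclear distance, then
\[
 \Big|\cS(2V)-\tfrac12\sum_jZ_j^2\Big|\le CZ^2(Zd_{\min})^{-1/3},\qquad
 \Big|\cS(2V)-\tfrac12Z^2\Big|\le CZ^2(Zd_{\max})^{1/2}.
\]
The constant $C$ is universal.
\end{thm}

The two theorems contain the main theorem of \cite{SS}, with $2/9$ in place of $1/30$. For fixed $M$, our error is smaller than Ivrii's when $d_{\min}\ll Z^{-5/9}$, and his is smaller when $d_{\min}\gg Z^{-5/9}$. One might therefore expect that the true uniform error is $O(Z^{5/3})$, as for atoms, at least if the constant may depend on $M$. This is false. For integer $Z$ let
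\[
 \Err(V)=E(Z,V)-E^\TF(Z,V)-\cS(2V).
\]

\begin{thm}[Optimality]\label{thm:opt}
(a) There are $c>0$ and a sequence of neutral molecules with $Z\to\infty$ and $M=O((\log Z)^2)$ such that $|\Err(V)|\ge cZ^{16/9}$.

(b) For every $\e>0$ there are a fixed $M$ and a sequence of neutral molecules with $M$ nuclei and $Z\to\infty$ such that $|\Err(V)|\ge Z^{16/9-\e}$.
\end{thm}

The exponent has a simple meaning. A cluster of nuclei of diameter $d$ can carry an almost degenerate shell of about $Zd$ electrons, and consecutive shells are about $Z^{1/2}d^{-3/2}$ apart. The outer electrons shift the shells by an amount of order $Z^{4/3}$, which $\cS$ does not see. At $d=Z^{-5/9}$ the shift equals the spacing, and it changes the energy by $Zd\cdot Z^{4/3}=Z^{16/9}$. We do not determine the best exponent for a given small $M$. Also, our error is measured by the total charge, so it is not an estimate per atom for bulk matter.

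Our main tool is the inequality
\begin{equation}\label{eq:intro}
 |\cR(W)|\le C\|W_+\|_\infty^{1/2}\|\Delta W\|_1,
\end{equation}
together with a local version. For $W=h^{-2}w$ the right side is smaller than the Weyl term by the sharp factor $h^2$. Such remainders are usually obtained by microlocal methods, under pointwise regularity assumptions (see \cite{Ivrii,Mik}). We derive (\ref{eq:intro}) by localizing the quadratic sum rule of Harrell and Stubbe \cite{HS}, which Stubbe \cite{Stubbe} used to prove sharp Lieb-Thirring inequalities. Since only the total mass of $\Delta W$ enters, the balls in the multi-scale analysis of \cite{IS,SS} can be replaced by level sets of $V$. Scott terms defined by a limit, for a single nucleus, appear in other models in \cite{SSS,EFS}.

The plan of the paper is the following. Sect.~\ref{sec:prelim} collects standard tools and a pointwise bound on densities. The local sum rule is proved in Sect.~\ref{sec:sum}, and (\ref{eq:intro}) in Sect.~\ref{sec:sc}. In Sect.~\ref{sec:screen} we estimate the effect of screening and prove Theorem~\ref{thm:S}. Theorem~\ref{thm:main} is proved in Sect.~\ref{sec:scott} and Theorem~\ref{thm:opt} in Sect.~\ref{sec:opt}. The clusters with degenerate shells are constructed in the appendices.

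\section{Preliminaries}\label{sec:prelim}

\subsection{Analytic tools}

Outside the appendices, $C$ and $c$ denote positive constants which are universal unless a dependence is indicated. One-body potentials $W$ are real, with $W\in L^{5/2}+L^\infty$ and $W_+\in L^{5/2}$. A density matrix is a trace class operator $0\le\gamma\le1$ on $L^2(\R^3)$, and $\rho_\gamma$ is its density. We write $\rho_W$ for the density of the projection onto the negative spectral subspace of $-\Delta-W$. The Coulomb form $D(f,g)=\frac12\iint f(x)g(y)|x-y|^{-1}dx\,dy$ is positive definite, and $D(f)=D(f,f)$.

We quote four results.

\begin{thm}[Lieb-Thirring inequality \cite{LT}]
We have $\Tr[-\Delta-W]_-\ge-C\int W_+^{5/2}$. The kinetic energy of a density matrix or of a fermionic wave function with density $\rho$ is at least $c\int\rho^{5/3}$.
\end{thm}

\begin{thm}[Lieb-Oxford inequality \cite{LO}]
A normalized $N$-particle wave function $\psi$ with density $\rho_\psi$ satisfies
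$\langle\psi,\sum_{i<j}|x_i-x_j|^{-1}\psi\rangle\ge D(\rho_\psi)-C\int\rho_\psi^{4/3}$.
\end{thm}

\begin{thm}[Lieb's variational principle \cite{Lieb81}]
If $\gamma$ is a density matrix with $2\Tr\gamma\le N$, then
$E(N,V)\le\cE(\gamma):=2\Tr[(-\frac12\Delta-V)\gamma]+D(2\rho_\gamma)$.
\end{thm}

\begin{thm}[Local maximum principle {\cite[Theorem 4.1]{HL}}]\label{thm:max}
Let $w\ge0$ be an $H^1$ function on the unit ball of $\R^4$ with $-\Delta w\le qw$ and $\|q\|_{5/2}\le A$. Then $w\le C_A\|w\|_2$ on the ball of radius $1/2$.
\end{thm}

For smooth bounded $\theta$ we put
\[
 \cR_\theta(W)=\Tr[\theta(-\Delta-W)\theta]_-+\frac1{15\pi^2}\int\theta^2W_+^{5/2},
\]
where the trace is the infimum of $\Tr[(-\Delta-W)\theta\gamma\theta]$ over density matrices. This quantity depends only on the restriction of $W$ to $\supp\theta$. For a finite family with $\sum_i\theta_i^2=1$,
\begin{equation}\label{eq:IMS}
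 0\le\sum_i\cR_{\theta_i}(W)-\cR(W)\le\int\rho_W\sum_i|\nabla\theta_i|^2 .
\end{equation}
The first inequality holds because $\sum_i\theta_i\gamma_i\theta_i$ is a density matrix whenever the $\gamma_i$ are. The second is the IMS formula, applied to the negative eigenfunctions. We also note the scaling law
\begin{equation}\label{eq:scale}
 \cR(b^2W(b\,\cdot))=b^2\cR(W).
\end{equation}

Let $f\in C_0^\infty$, and let $M_rf(x)$ be its mean over the sphere of radius $r$ about $x$. By Newton's theorem, $M_rf-f=(4\pi)^{-1}(|x|^{-1}-r^{-1})_+*\Delta f$. This and an integration by parts give
\begin{equation}\label{eq:mean}
 \|M_rf-f\|_1\le r^2\|\Delta f\|_1,\qquad \|\nabla f\|_2^2\le\|f\|_\infty\|\Delta f\|_1 .
\end{equation}
A Coulomb potential of charge $Z$ satisfies $\int_\Omega V\le CZ|\Omega|^{2/3}$ for every set $\Omega$. Hence
\begin{equation}\label{eq:weak}
 |\{V\ge\Lambda\}|\le C(Z/\Lambda)^3,\qquad\int(V-\nu)_+^{5/2}\le CZ^3\nu^{-1/2}.
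\end{equation}
Finally, split $|x|^{-1}$ into the potential of a uniformly charged sphere of radius $r$ and a remainder. This gives
\begin{equation}\label{eq:pot}
 \big\|\sigma*|x|^{-1}\big\|_\infty\le Cr^{1/5}\|\sigma\|_{5/3}+C\min\big\{r^{-1}\|\sigma\|_1,\;r^{-1/2}D(\sigma)^{1/2}\big\}.
\end{equation}

\subsection{Thomas-Fermi theory}\label{sec:tf}

The energy $E^\TF(N,V)$ is the minimum of
\[
 \cE^\TF(\rho)=\tfrac3{10}(3\pi^2)^{2/3}\int\rho^{5/3}-\int V\rho+D(\rho)
\]
over $\rho\ge0$ with $\int\rho\le N$. The following facts are proved in \cite{LS}. The minimizer $\rho^\TF$ exists and has mass $\min\{N,Z\}$. For $N\ge Z$ it is the minimizer without constraint on the mass. There is $\nu^\TF\ge0$, equal to zero for $N\ge Z$, such that
\[
 \tfrac12(3\pi^2\rho^\TF)^{2/3}=(V-\rho^\TF*|x|^{-1}-\nu^\TF)_+ .
\]

For $\sigma\ge0$, $\nu>0$ and $U=\sigma*|x|^{-1}+\nu$ we define
\begin{align*}
 \cF^\TF(\sigma,\nu)&=-\frac1{15\pi^2}\int(2V-2U)_+^{5/2}-\nu N-D(\sigma),\\
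 \cF(\sigma,\nu)&=2\Tr[-\tfrac12\Delta-V+U]_--\nu N-D(\sigma).
\end{align*}
Then
\begin{equation}\label{eq:FF}
 \cF(\sigma,\nu)=\cF^\TF(\sigma,\nu)+\cR(2V-2U).
\end{equation}
The minimum of $\frac3{10}(3\pi^2)^{2/3}t^{5/3}-wt$ over $t\ge0$ is $-(2w)_+^{5/2}/(15\pi^2)$. Therefore, for every $\rho\ge0$,
\begin{equation}\label{eq:dual}
 \cF^\TF(\sigma,\nu)\le\cE^\TF(\rho)-D(\rho-\sigma)-\nu\Big(N-\int\rho\Big).
\end{equation}
In particular $\cF^\TF\le E^\TF$. By the Thomas-Fermi equation, $\cF^\TF(\rho^\TF,\nu)\to E^\TF$ as $\nu\downarrow\nu^\TF$.

\subsection{A pointwise bound on densities}

\begin{lemma}[Density bound]\label{lm:dens}
Let $V$ be a Coulomb potential or zero, and let $\Lambda\ge0$. If $W\le V+\Lambda$, then $\rho_W\le C(V+\Lambda)^{3/2}$. For two such potentials,
\begin{equation}\label{eq:pert}
 |\cR(W_1)-\cR(W_2)|\le C\int|W_1-W_2|(V+\Lambda)^{3/2}.
\end{equation}
If $|W|\le A$, the orthonormal eigenfunctions $u_j$ of $-\Delta-W$ with eigenvalues $E_j<0$ also satisfy $\sum_j|\nabla u_j|^2\le C_A$.
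\end{lemma}

\begin{proof}
For a finite sequence with $\sum c_j^2=1$, put $w(x,t)=\sum_jc_j\cos(t|E_j|^{1/2})u_j(x)$, with the $u_j$ real. Then $-\Delta_{x,t}w=Ww$ and $\|w(\cdot,t)\|_2\le1$. By Kato's inequality, $-\Delta_{x,t}|w|\le(V+\Lambda)|w|$.

For all $x$, $R$ and $r$ we have $(r^{-3}\int_{B(x,r)}|y-R|^{-5/2}dy)^{2/5}\le C|x-R|^{-1}$. So Minkowski's inequality gives
\[
 \Big(r^{-3}\int_{B(x,r)}(V+\Lambda)^{5/2}\Big)^{2/5}\le C(V(x)+\Lambda).
\]
Theorem~\ref{thm:max}, rescaled to the radius $r=(V(x)+\Lambda)^{-1/2}$, yields $w(x,0)^2\le Cr^{-3}$. The supremum of the left side over $(c_j)$ is $\rho_W(x)$. For bounded $W$, the interior gradient estimate gives the last statement in the same way.

Finally, the variational principle gives
\[
 \Tr[-\Delta-W_1]_--\Tr[-\Delta-W_2]_-\le\int(W_2-W_1)\rho_{W_2},
\]
and (\ref{eq:pert}) follows.
\end{proof}

\section{The local sum rule}\label{sec:sum}

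In this section $W\in C_0^\infty(\R^3)$, $|W|\le A$ and $H=-\Delta-W$. Constants may depend on $A$. The operator $H$ has finitely many negative eigenvalues $E_j$, with real, smooth, exponentially decaying orthonormal eigenfunctions $u_j$. For $\lambda\le0$ and $s=0,1,2$ we put
\[
 n_s(x,\lambda)=\sum_{E_j<\lambda}(\lambda-E_j)^su_j(x)^2,\qquad
 \cD_\lambda=7n_2-4(\lambda+W)n_1 .
\]
The phase space approximation of $\cD_\lambda$ is zero. The next theorem bounds the deviation.

\begin{thm}[Local sum rule]\label{thm:sum}
Let $\psi\in C_0^\infty$ be real with $|\psi|\le A$, and put $m=\|\Delta W\|_1+\|\Delta\psi\|_1$. Then $|\int\psi\cD_\lambda|\le Cm$ for all $\lambda\le0$.
\end{thm}

\begin{proof}
By Lemma~\ref{lm:dens}, the functions $n_s$, $\cD_\lambda$ and $\sum_j|\nabla u_j|^2$ are bounded by $C$. By (\ref{eq:mean}), convolution with a fixed radial mollifier changes $\psi$ by at most $Cm$ in $L^1$. We may thus assume $|\Delta\psi|\le C$, and then
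\begin{equation}\label{eq:L2}
 \|\nabla W\|_2^2+\|\nabla\psi\|_2^2+\|\nabla^2\psi\|_2^2\le Cm .
\end{equation}

All sums over $j$ and $k$ below run over the eigenvalues less than $\lambda$. Let $a_j=\lambda-E_j$, and let $Q$ be the spectral projection of $H$ for $[\lambda,\infty)$. The operators $X_i=\psi\partial_i+\frac12(\partial_i\psi)$, $i=1,2,3$, are skew-symmetric. We evaluate
\[
 \Sigma=\sum_{i,j}a_j\langle X_iu_j,(H-\lambda)x_iu_j\rangle
\]
in two ways.

First, $(H-E_j)x_iu_j=-2\partial_iu_j$. Integration by parts and the eigenvalue equation give
\[
 \langle X_iu_j,x_iu_j\rangle=-\tfrac12\int\psi u_j^2,\qquad
 \sum_i\langle X_iu_j,\partial_iu_j\rangle=\int\big(\psi(E_j+W)+\tfrac14\Delta\psi\big)u_j^2 .
\]
Since $H-\lambda=H-E_j-a_j$, we obtain
\[
 2\Sigma=\int\psi\cD_\lambda-\int n_1\Delta\psi .
\]
It is therefore enough to show that $|\Sigma|\le Cm$.

Second, the contribution of $1-Q$ to $\Sigma$ is $-\sum_{i,j,k}a_ja_k\langle X_iu_j,u_k\rangle\langle u_k,x_iu_j\rangle$. This vanishes by antisymmetry in $j$ and $k$. Hence
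\[
 \Sigma=-2\sum_{i,j}\Big\langle QX_iu_j,\frac{a_j(H-\lambda)}{H-E_j}\,Q\partial_iu_j\Big\rangle .
\]
On the range of $Q$ the fraction lies between $0$ and $\frac14(H-E_j)$. Thus $|\Sigma|^2\le\mathcal Q(X)\mathcal Q(\partial)$, where for skew-symmetric $Y_1,Y_2,Y_3$
\[
 \mathcal Q(Y):=\sum_{i,j}\langle QY_iu_j,(H-E_j)QY_iu_j\rangle=\sum_{i,j}\langle Y_iu_j,(H-E_j)Y_iu_j\rangle .
\]
The projection could be dropped because $\sum_{j,k}(E_k-E_j)\langle u_k,Y_iu_j\rangle^2=0$.

Fix $i$ and $j$. Write $u=u_j$, $v=\partial_iu$, $\phi=\frac12\partial_i\psi$ and $q(f,g)=\langle f,(H-E_j)g\rangle$. Then $(H-E_j)v=u\,\partial_iW$, and so
\[
 \mathcal Q(\partial)=-\tfrac12\int n_0\Delta W\le Cm .
\]
For $X_iu=\psi v+\phi u$ we compute
\begin{align*}
 q(\psi v,\psi v)&=\int|\nabla\psi|^2v^2+\int\psi^2uv\,\partial_iW,\qquad
 q(\phi u,\phi u)=\int|\nabla\phi|^2u^2,\\
 q(\psi v,\phi u)&=\int\phi\psi u^2\partial_iW+\int v\big(2\nabla\psi\cdot\nabla(\phi u)+\phi u\Delta\psi\big).
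\end{align*}
The terms $\int\psi^2uv\,\partial_iW$ add up to $-\frac12\int n_0\,{\rm div}(\psi^2\nabla W)$, which is $O(m)$. After summation over $j$, every other integrand is at most $C$ times a product of two of the functions in (\ref{eq:L2}). Hence $\mathcal Q(X)\le Cm$.
\end{proof}

Since $\partial_\lambda n_2=2n_1$, the sum rule is an approximate differential equation in $\lambda$. The next lemma will fix the constant of integration.

\begin{lemma}[Smooth functions of $H$]\label{lm:smooth}
For $f\in C_0^\infty((-\infty,0))$,
\[
 \int\Big|f(H)(x,x)-\int f(p^2-W(x))\frac{dp}{(2\pi)^3}\Big|\,dx\le C_f\|\Delta W\|_1 .
\]
\end{lemma}

\begin{proof}
We use the Helffer-Sj\"ostrand formula $f(H)=\pi^{-1}\int\bar\partial\tilde f(z)(H-z)^{-1}d^2z$, where $\tilde f\in C_0^\infty(\C)$ and $|\bar\partial\tilde f|\le C_f|\im z|^4$ (see \cite{DS}). Fix $x$. Put $\delta=W-W(x)$, $G=(H-z)^{-1}$ and $G_0=(-\Delta-W(x)-z)^{-1}$. Then
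\[
 G-G_0=G_0\delta G_0+G_0\delta G\delta G_0 .
\]
The operator $G_0$ is convolution with a radial function. For $z\in\supp\tilde f$ this function is bounded by $g(y)=|y|^{-1}e^{-c|\im z||y|}$, uniformly in $x$. As $g\in L^2$, the kernel of $G-G_0$ is continuous. Its value at $(x,x)$ is bounded by
\[
 \int g(y)^2\Big(|M_{|y|}W(x)-W(x)|+|\im z|^{-1}|W(x+y)-W(x)|^2\Big)dy .
\]
By (\ref{eq:mean}), the integral of this over $x$ is at most $C_f|\im z|^{-4}\|\Delta W\|_1$.
\end{proof}

\section{Semiclassical estimate of $\Tr[\theta(-\Delta-W)\theta]_-$}\label{sec:sc}

\begin{thm}[Local semiclassics]\label{thm:local}
Let $\theta,W\in C_0^\infty$ be real, with $|\theta|\le1$, $|W|\le A\Lambda$, and $W\ge\Lambda/A$ on $\supp\theta$. Then
\[
 |\cR_\theta(W)|\le C_A\Lambda^{1/2}\big(\|\Delta W\|_1+\Lambda\|\Delta\theta\|_1\big).
\]
\end{thm}

\begin{proof}
By scaling we may take $\Lambda=1$. Let $m=\|\Delta W\|_1+\|\Delta\theta\|_1$. Use $H\ge H_-$ for a lower bound, and the negative spectral projection as a trial state for an upper bound. This gives
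\[
 0\le\Tr[\theta H\theta]_-+\int\theta^2n_1(\cdot,0)\le\int|\nabla\theta|^2\rho_W\le Cm .
\]
It remains to compare $n_1(\cdot,0)$ with $W^{5/2}/(15\pi^2)$.

On $\supp\theta$, and for $-1/(2A)\le\lambda\le0$, we have
\[
 \partial_\lambda\big[(\lambda+W)^{-7/2}n_2\big]=-\tfrac12(\lambda+W)^{-9/2}\cD_\lambda .
\]
Therefore
\[
 n_2(\cdot,\lambda)=(\lambda+W)^{7/2}\Big(W^{-7/2}n_2(\cdot,0)+\frac12\int_\lambda^0(s+W)^{-9/2}\cD_s\,ds\Big).
\]
Average this against a smooth probability density $g(\lambda)$ with compact support in $(-1/(2A),0)$. The left side becomes $f(H)(x,x)$, where $f\in C_0^\infty((-\infty,0))$ equals $\int g(\lambda)(\lambda-E)_+^2d\lambda$ for $E\ge-A$. Its phase space approximation is $\frac4{105\pi^2}F(W)$, with $F(w)=\int g(\lambda)(\lambda+w)^{7/2}d\lambda$. Since $4Wn_1(\cdot,0)=7n_2(\cdot,0)-\cD_0$, we find on $\supp\theta$
\begin{multline*}
 n_1(\cdot,0)-\frac{W^{5/2}}{15\pi^2}=-\frac{\cD_0}{4W}
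 +\frac{7W^{5/2}}{4F(W)}\bigg(f(H)(x,x)-\frac{4F(W)}{105\pi^2}\\
 -\frac12\int g(\lambda)\int_\lambda^0\frac{(\lambda+W)^{7/2}}{(s+W)^{9/2}}\,\cD_s\,ds\,d\lambda\bigg).
\end{multline*}
Multiply by $\theta^2$ and integrate. Each $\cD_s$ is tested against a function $\psi=\theta^2G(W)$, where $G$ is smooth and has two uniformly bounded derivatives on $[1/A,A]$. The chain rule and (\ref{eq:mean}) give $\|\Delta\psi\|_1\le Cm$. By Theorem~\ref{thm:sum} and Lemma~\ref{lm:smooth}, the integral is $O(m)$.
\end{proof}

Our localization functions will be functions of the potential. When $\Delta\Phi$ is a measure, $\|\Delta\Phi\|_1$ denotes its total variation.

\begin{lemma}[Level set localization]\label{lm:level}
Let $\Phi$ be a smooth bounded function, or the sum of such a function and a Coulomb potential. Assume that $\{\Phi>t\}$ is bounded for every $t>0$. Let $F$ be smooth and constant near $+\infty$, with $F''\in C_0^\infty((0,\infty))$. Then
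\[
 \|\Delta F(\Phi/\Lambda)\|_1\le C_F\Lambda^{-1}\|\Delta\Phi\|_1 .
\]
\end{lemma}

\begin{proof}
Choose a smooth $G$ with $G'\ge|F''|$ which vanishes near $(-\infty,0]$ and is constant near $+\infty$. Then
\[
 \Lambda^{-1}\int G'(\Phi/\Lambda)|\nabla\Phi|^2=-\int G(\Phi/\Lambda)\Delta\Phi\le C_F\|\Delta\Phi\|_1 .
\]
The claim follows from the chain rule.
\end{proof}

We fix smooth functions $\chi,\bar\chi\ge0$ with $\chi^2+\bar\chi^2=1$, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. We also fix a smooth nondecreasing $T$ with $T(s)\le s$, equal to $s$ for $s\le1$ and constant for $s\ge2$. Given $\theta$, we write $\bar\theta=(1-\theta^2)^{1/2}$.

\begin{cor}[Bounded potentials]\label{cor:global}
If $W$ is smooth and bounded and $\{W>0\}$ is bounded, then (\ref{eq:intro}) holds with a universal constant.
\end{cor}

\begin{proof}
Let $\Lambda_k=2^{-k}\|W_+\|_\infty$ and $W_k=\Lambda_kT(W/\Lambda_k)$. Then $W_0=W$, and $\cR(W_k)\to0$ by the Lieb-Thirring inequality.

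Put $\theta=\chi(4W/\Lambda_k)$. The potentials $W_k$ and $W_{k+1}$ agree on $\supp\bar\theta$. Their densities are at most $C\Lambda_k^{3/2}$, by Lemma~\ref{lm:dens}. On $\supp\theta$ they are at least $\Lambda_k/4$, and multiplying them by $\chi(8W/\Lambda_k)$ does not change them there. So (\ref{eq:IMS}), Theorem~\ref{thm:local}, Lemma~\ref{lm:level} and (\ref{eq:mean}) give
\[
 |\cR(W_k)-\cR(W_{k+1})|\le C\Lambda_k^{1/2}\|\Delta W\|_1 .
\]
Now sum over $k$.
\end{proof}

\section{Semiclassics for screened Coulomb potentials}\label{sec:screen}

Let $V$ be a Coulomb potential of charge $Z$. A \emph{screening potential of size $\nu$} is a function $U=\sigma*|x|^{-1}+\nu_0$, where $\nu_0>0$, $\sigma\in L^1\cap L^{5/3}$ is real, and
\[
 \|\sigma\|_1\le3Z,\qquad|\sigma|*|x|^{-1}+\nu_0\le\nu .
\]

\begin{thm}[Comparison of screenings]\label{thm:screen}
Let $U_1,U_2$ be screening potentials of size $\Lambda/100$, and let $\delta=\sup_{V\ge\Lambda}|U_1-U_2|$. Then
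\[
 |\cR(V-U_1)-\cR(V-U_2)|\le C\big(Z\Lambda^{1/2}+\delta^2Z^3\Lambda^{-5/2}\big).
\]
\end{thm}

\begin{proof}
Cutting off and mollifying $\sigma$ preserves the size of $U$ and approximates $U$ uniformly. As $\nu_0>0$, the quantity $\cR(V-U)$ is continuous under this approximation. So we assume $\sigma_1,\sigma_2\in C_0^\infty$. Put $\Lambda_k=2^k\Lambda$ for $k\ge0$.

Let $F$ be smooth, zero near $(-\infty,0]$ and constant near $+\infty$. We first show that, for $U=U_1$ and $U=U_2$,
\begin{equation}\label{eq:UF}
 \|\Delta(UF(V/\Lambda_k))\|_1\le C_F2^{-k}Z .
\end{equation}
Let $f=F(V/\Lambda_k)$, and let $\tilde f$ be a function of the same form which equals $1$ on $\supp f$. By Lemma~\ref{lm:level} and (\ref{eq:mean}), the quantities $\|\Delta f\|_1$, $\|\Delta(\tilde f^2)\|_1$ and $\|\nabla f\|_2^2$ are at most $CZ/\Lambda_k$. Moreover,
\[
 \int_{\supp\tilde f}|\Delta U|\le\frac C{\Lambda_k}\int V|\sigma|=\frac C{\Lambda_k}\sum_jZ_j\,(|\sigma|*|x|^{-1})(R_j)\le C2^{-k}Z .
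\]
Hence
\[
 \int\tilde f^2|\nabla U|^2=\tfrac12\int U^2\Delta(\tilde f^2)-\int\tilde f^2U\Delta U\le C2^{-k}Z\Lambda .
\]
The product rule and the Cauchy-Schwarz inequality now give (\ref{eq:UF}).

We pass from $U_2$ to $U_1$ one level at a time, through the potentials
\[
 \Phi_k=V-U_1+(U_1-U_2)\chi(V/\Lambda_k).
\]
By (\ref{eq:pert}) and (\ref{eq:weak}), $\cR(\Phi_k)\to\cR(V-U_1)$ as $k\to\infty$.

\emph{The low levels.} The potentials $\Phi=\Phi_0$ and $\Psi=V-U_2$ agree on $\{V\ge2\Lambda\}$. So do their truncations $\tilde\Phi=5\Lambda T(\Phi/5\Lambda)$ and $\tilde\Psi=5\Lambda T(\Psi/5\Lambda)$. On $\{V\le4\Lambda\}$ we have $\tilde\Phi=\Phi$ and $\tilde\Psi=\Psi$. Apply (\ref{eq:IMS}) to all four potentials, with $\theta=\chi(V/2\Lambda)$ and $\bar\theta$. By Lemmas~\ref{lm:dens} and~\ref{lm:level}, each localization error is at most $CZ\Lambda^{1/2}$. The localized terms cancel in pairs, so
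\[
 \cR(\Phi)-\cR(\Psi)=\cR(\tilde\Phi)-\cR(\tilde\Psi)+O(Z\Lambda^{1/2}).
\]
By (\ref{eq:UF}) and Lemma~\ref{lm:level}, $\|\Delta\tilde\Phi\|_1+\|\Delta\tilde\Psi\|_1\le CZ$. Corollary~\ref{cor:global} shows that the right side is $O(Z\Lambda^{1/2})$.

\emph{The high levels.} The function $Y=\Phi_k-\Phi_{k+1}$ is supported in $\{\Lambda_k\le V\le4\Lambda_k\}$, and $|Y|\le\delta\le\Lambda/50$. For $|t|\le2^k$ consider
\[
 g(t)=\cR(\Phi_{k+1}+tY)-\cR(\Phi_{k+1}).
\]
Let $\theta=\chi(2V/\Lambda_k)\bar\chi(V/4\Lambda_k)$. Then $Y=0$ on $\supp\bar\theta$. On $\supp\theta$ the potential $\Phi_{k+1}+tY$ is at least $\Lambda_k/4$, and its density is at most $C\Lambda_k^{3/2}$. There it equals
\[
 W=F(V/\Lambda_k)(\Phi_{k+1}+tY),
\]
where $F\in C_0^\infty((0,\infty))$ is $1$ on $[1/2,8]$. We have $|W|\le C\Lambda_k$, and $\|\Delta W\|_1\le CZ$ by Lemma~\ref{lm:level} and (\ref{eq:UF}). Thus (\ref{eq:IMS}) and Theorem~\ref{thm:local} give
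\[
 |g(t)|\le CZ\Lambda_k^{1/2}\qquad\text{for }|t|\le2^k .
\]

The eigenvalue sum is concave in $t$. By (\ref{eq:weak}), the second derivative of the phase space term is at most $K=C\delta^2Z^3\Lambda_k^{-5/2}$. So $\tilde g(t)=g(t)-Kt^2$ is concave and vanishes at $0$. This implies
\[
 2^{-k}\tilde g(2^k)\le\tilde g(1)\le-2^{-k}\tilde g(-2^k).
\]
Consequently
\[
 |\cR(\Phi_k)-\cR(\Phi_{k+1})|\le C2^{-k}Z\Lambda_k^{1/2}+2^{k+1}K\le C2^{-k/2}\big(Z\Lambda^{1/2}+\delta^2Z^3\Lambda^{-5/2}\big).
\]
Summation over $k$ completes the proof.
\end{proof}

\begin{cor}[Scott corrected semiclassics]\label{cor:screen}
The limit $\cS(V)$ exists. If $U$ is a screening potential of size $\nu\le AZ^2$, then
\[
 |\cR(V-U)-\cS(V)|\le C_AZ^{4/3}\nu^{1/3}.
\]
\end{cor}

\begin{proof}
For two screening potentials of size $\nu$, take $\Lambda=100A^{1/3}(Z\nu)^{2/3}\ge100\nu$ in Theorem~\ref{thm:screen}. Since $\delta\le2\nu$, the bound is $C_AZ^{4/3}\nu^{1/3}$. Applied to two constants, this shows that the limit exists. Then let $U_2$ be a constant which tends to zero.
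\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
We prove the equivalent statements for $\cS(V)$, with $\frac18$ in place of $\frac12$. Corollary~\ref{cor:screen} with $U=Z^2$, the Lieb-Thirring inequality and (\ref{eq:weak}) give $|\cS(V)|\le CZ^2$. For hydrogen,
\[
 \Tr\Big[-\Delta-\frac Z{|x|}+\nu\Big]_-=\sum_{1\le n\le Z/(2\sqrt\nu)}\Big(\nu n^2-\frac{Z^2}4\Big)=-\frac{Z^3}{12\sqrt\nu}+\frac{Z^2}8+O(Z\sqrt\nu).
\]
The first term is the phase space approximation, so $\cS(Z/|x|)=Z^2/8$.

Let $d=d_{\min}$ and $\nu=Z/d$. We may assume $Zd\ge1$. Let $v_j$ be $Z_j|x-R_j|^{-1}$ minus the potential of the same charge spread uniformly over $B(R_j,d/8)$. It vanishes outside that ball. Corollary~\ref{cor:screen} gives
\[
 \cR\Big(\sum_jv_j-\nu\Big)=\cS(V)+O(Z^{4/3}\nu^{1/3}),\qquad
 \cR(v_j-\nu)=\frac{Z_j^2}8+O(Z_j^{4/3}\nu^{1/3}).
\]
If $\nu>Z_j^2$, the second estimate follows instead from the Lieb-Thirring inequality.

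Now use (\ref{eq:IMS}) with $\theta_j=\bar\chi(8|x-R_j|/d)$ and the complementary function. By the Lieb-Thirring inequality, $-\Delta-V+\nu$ has at most $CZ^3\nu^{-3/2}$ negative eigenvalues, and the same holds for each nucleus separately. Hence
\[
 \Big|\cR\Big(\sum_jv_j-\nu\Big)-\sum_j\cR(v_j-\nu)\Big|\le Cd^{-2}Z^3\nu^{-3/2}=CZ^2(Zd)^{-1/2}.
\]
This proves the estimate involving $d_{\min}$.

Finally let $V'=Z|x-R_1|^{-1}$. By (\ref{eq:pert}), $|\cS(V)-\cS(V')|\le C\int|V-V'|(V+V')^{3/2}$. Scaling and H\"older's inequality give, uniformly in $b$,
\[
 \int\big||x-a|^{-1}-|x-a'|^{-1}\big|\,|x-b|^{-3/2}dx\le C|a-a'|^{1/2}.
\]
With Jensen's inequality for $(V+V')^{3/2}$, we get $|\cS(V)-\cS(V')|\le CZ^{5/2}d_{\max}^{1/2}$.
\end{proof}

\section{Proof of the Scott correction}\label{sec:scott}

Let $1\le N\le3Z$. If $\rho\ge0$ and $\int\rho\le N$, then (\ref{eq:pot}) gives
\[
 \rho*|x|^{-1}\le CN^{1/6}\Big(\int\rho^{5/3}\Big)^{1/2},\qquad
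 \int V\rho\le CZN^{1/6}\Big(\int\rho^{5/3}\Big)^{1/2}.
\]
Together with the Lieb-Thirring inequality, this shows that $\cE^\TF$, $\cE$ and $H(N,V)$ are bounded below by $-CZ^2N^{1/3}$. It also shows that, in each of the three models, the density of a state of nonpositive energy satisfies
\begin{equation}\label{eq:apriori}
 \int\rho\le N,\qquad\int\rho^{5/3}\le CZ^2N^{1/3}.
\end{equation}

We call $(\sigma,\nu)$ \emph{admissible} if $\sigma\ge0$ satisfies (\ref{eq:apriori}) and $0<\nu\le CZ^2N^{-2/3}$. In that case $2U=2\sigma*|x|^{-1}+2\nu$ is a screening potential of size $CZ^2N^{-2/3}$ for $2V$. By (\ref{eq:FF}) and Corollary~\ref{cor:screen},
\begin{equation}\label{eq:adm}
 \cF(\sigma,\nu)=\cF^\TF(\sigma,\nu)+\cS(2V)+O(Z^2N^{-2/9}).
\end{equation}
Both $\cF$ and $\cF^\TF$ are at most $-\nu N$. So the bound on $\nu$ holds automatically if one of them is at least $-CZ^2N^{1/3}$. Note also that $ZN^{2/3}\le3Z^2N^{-2/9}$.

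\begin{lemma}[Lower bound]
There is an admissible pair $(\sigma_-,\nu_-)$ with
\[
 E(N,V)\ge\cF(\sigma_-,\nu_-)-CZN^{2/3},\qquad\cF^\TF(\sigma_-,\nu_-)\ge E^\TF(N,V)-ZN^{2/3}.
\]
\end{lemma}

\begin{proof}
Take $\sigma_-=\rho^\TF$ and $\nu_-$ slightly larger than $\nu^\TF$. This gives the second inequality and admissibility.

Since $\cF\le0$, it suffices to consider wave functions $\psi$ of nonpositive energy. For these, (\ref{eq:apriori}) gives $\int\rho_\psi^{4/3}\le CZN^{2/3}$. The first inequality follows from the Lieb-Oxford inequality, the bound $D(\rho_\psi)\ge2D(\rho_\psi,\sigma_-)-D(\sigma_-)$ and the Pauli principle.
\end{proof}

Because (\ref{eq:adm}) holds for all admissible pairs, we can use a self-consistent trial state. We never need to compare its density with $\rho^\TF$.

\begin{lemma}[Upper bound]
There is an admissible pair $(\sigma_+,\nu_+)$ with
\[
 E(N,V)\le\cF(\sigma_+,\nu_+)+ZN^{2/3}.
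\]
\end{lemma}

\begin{proof}
The reduced Hartree-Fock functional $\cE$ has a minimizer $\gamma$ among the density matrices with $2\Tr\gamma\le N$ (cf.\ \cite{Sol}). Indeed, the kinetic energy is bounded along a minimizing sequence. The constraint survives weak limits, the kinetic energy and $D$ are lower semicontinuous, and $\int V\rho_\gamma$ is continuous.

Put $\sigma_+=2\rho_\gamma$ and $H_+=-\frac12\Delta-V+\sigma_+*|x|^{-1}$. The constraint set is convex, so $\gamma$ also minimizes $\gamma'\mapsto\Tr[H_+\gamma']$ on it. Filling the lowest eigenvalues, we find
\[
 2\Tr[H_+\gamma]=\sup_{\nu>0}\big(2\Tr[H_++\nu]_--\nu N\big).
\]
Hence $E(N,V)\le\cE(\gamma)=2\Tr[H_+\gamma]-D(\sigma_+)=\sup_{\nu>0}\cF(\sigma_+,\nu)$. Choose $\nu_+$ which attains the supremum up to $ZN^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Insert (\ref{eq:adm}) into the two lemmas, and use $\cF^\TF\le E^\TF$ in the upper bound.
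\end{proof}

Comparing the upper bound with the lower bound, we also obtain
\begin{equation}\label{eq:nearmax}
 \cF^\TF(\sigma_\pm,\nu_\pm)\ge E^\TF(N,V)-CZ^2N^{-2/9}.
\end{equation}

\section{Optimality of the error term}\label{sec:opt}

We first show that, for a small cluster, the electrons act on the remainder as a constant potential. Let $\rho_*$ be the Thomas-Fermi density of the neutral atom with potential $Z/|x|$. By scaling, $2\int\rho_*/|x|=c_*Z^{4/3}$ with a universal $c_*>0$.

\begin{lemma}[Small clusters]\label{lm:small}
If $N=Z$ is large and $|R_j|\le Z^{-1/2}$ for all $j$, then
\[
 \Err(V)=\cR(2V-c_*Z^{4/3})-\cS(2V)+O(Z^{16/9-1/900}).
\]
\end{lemma}

\begin{proof}
Put $\tau=Z^{-1/60}$. We have
\begin{equation}\label{eq:shift}
 \big\||x-a|^{-1}-|x|^{-1}\big\|_{5/2}=C|a|^{1/5}.
\end{equation}
So, on densities satisfying (\ref{eq:apriori}), the Thomas-Fermi functionals of the molecule and of the atom differ by at most $C\tau^2Z^{7/3}$. The density $\rho_*$ is an unconstrained minimizer of the atomic functional. Hence
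\[
 \cE^\TF((1-\tau)\rho_*)\le E^\TF(Z,V)+C\tau^2Z^{7/3}.
\]
Now (\ref{eq:dual}) with $\rho=(1-\tau)\rho_*$, together with (\ref{eq:nearmax}), gives
\[
 D(\sigma_\pm-\rho_*)\le C\tau^2Z^{7/3},\qquad\nu_\pm\le C\tau Z^{4/3}.
\]
Use (\ref{eq:pot}) with $r=\tau Z^{-1/3}$, and (\ref{eq:shift}). It follows that $U_\pm=\sigma_\pm*|x|^{-1}+\nu_\pm$ satisfies
\[
 |2U_\pm(x)-c_*Z^{4/3}|\le CZ^{4/3-1/300}\qquad\text{for }|x|\le2Z^{-1/2}.
\]
This ball contains $\{2V\ge\Lambda\}$ for $\Lambda=Z^{14/9-1/450}$. Theorem~\ref{thm:screen} yields
\[
 \cR(2V-2U_\pm)=\cR(2V-c_*Z^{4/3})+O(Z^{16/9-1/900}).
\]
The claim follows from (\ref{eq:FF}) and the two lemmas of Sect.~\ref{sec:scott}.
\end{proof}

Let $V^0$ be a Coulomb potential of charge $L^2$ with all nuclei in $\{|x|\le2\}$. We say that $V^0$ has a \emph{shell of weight $\eta$} if there is a finite rank operator $0\le B\le1$, whose range consists of smooth functions supported in $\{|x|\le2\}$, such that
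\[
 \Tr B\ge\eta L^2,\qquad\|(-\Delta-V^0)B\|_{\rm tr}\le L^{3/4}\Tr B .
\]
Here $\|\cdot\|_{\rm tr}$ is the trace norm.

\begin{lemma}[Effect of a shell]\label{lm:shell}
There are $\eta_0,L_0,c>0$ with the following property. Suppose that $V^0$ has $M$ nuclei and a shell of weight $\eta$, where $L\ge L_0$ and $L^{-1/10000}\le\eta\le\eta_0$. Then there is a neutral molecule with at most $M+12$ nuclei and with $Z$ comparable to $L^{9/2}$ such that $|\Err(V)|\ge c\eta^8Z^{16/9}$.
\end{lemma}

\begin{proof}
We move the shell through the Fermi level by means of twelve distant nuclei. Let $\varrho=\eta^{-2}$. For $i=1,2$ let $o_i$ be the potential of a total charge $2\varrho$, divided equally among the six points at distance $i\varrho$ from the origin on the coordinate axes. A harmonic function with octahedral symmetry has no Taylor terms of degree $1$, $2$ or $3$. Hence
\[
 o_1=2+O(\eta^8),\qquad o_2=1+O(\eta^8)\qquad\text{on }\{|x|\le3\}.
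\]
For $0\le t\le1$ put
\[
 V_t=V^0+L\big(to_1+(1-t)o_2\big).
\]
This is a Coulomb potential of charge $Q=L^2+2L\varrho$. Choose $s\in[\eta^7,2\eta^7]$ such that $1/s$ is an even integer.

\emph{Step 1: $|\cS(V_t)-\cS(V^0)|\le CL^3$.} Spread each new charge uniformly over a ball of radius $L^{-1/2}$. At distance $r$ from the center of such a ball, the potential changes by at most $L\varrho/r$, and $V_t\le C(L^2/\varrho+L\varrho/r)$. By (\ref{eq:pert}), the spreading changes $\cR(V_t-\nu)$ by at most
\[
 C\big(L^3\varrho^{-1/2}+L^{9/4}\varrho^{5/2}\big)\le CL^3 .
\]
The potential of the spread charges is at most $CL^{3/2}\varrho$ everywhere. It is at most $CL$ on $\{V^0\ge L^2\}\subset\{|x|\le3\}$. Apply Theorem~\ref{thm:screen} to $V^0$, with a negative $\sigma$, $\Lambda=L^2$ and $\delta\le CL$. Letting $\nu\to0$ proves the claim.

\emph{Step 2.} Let $s\le t\le1-s$ and $|e-1-t|\le\eta^8$. We claim that
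\begin{equation}\label{eq:kink}
 \cR(V_{t+s}-eL)+\cR(V_{t-s}-eL)-2\cR(V_t-eL)\le-\tfrac15\eta^8L^3 .
\end{equation}
Put $H=-\Delta-V_t+eL$ and $Y=sL(o_1-o_2)$. Then
\[
 \|HB\|_{\rm tr}\le C\eta^8L\Tr B,\qquad\Tr[YB]\ge\tfrac12sL\Tr B .
\]
Let $\gamma$ be the negative spectral projection of $H$, and let $J=(1-B)^{1/2}$. Both $J\gamma J$ and $J\gamma J+B$ are density matrices. We use them as trial states for $H+Y$ and $H-Y$, respectively. Since $1-J=B(1+J)^{-1}$, we have $\|JHJ-H\|_{\rm tr}\le2\|HB\|_{\rm tr}$. Therefore, for small $\eta_0$,
\[
 \Tr[H+Y]_-+\Tr[H-Y]_--2\Tr[H]_-\le5\|HB\|_{\rm tr}-\Tr[YB]\le-\tfrac14\eta^8L^3 .
\]

The second difference of the phase space term is at most $C\int Y^2(V^0+Lo_1+Lo_2)^{1/2}$. Rescale $x$ by $\varrho$. Then $o_1-o_2$ becomes a fixed function in $L^2\cap L^{5/2}$. The square root of a Coulomb potential of unit charge is bounded in $L^5+L^\infty$. So the integral is at most $Cs^2\varrho^{5/2}L^3\le C\eta^9L^3$, and (\ref{eq:kink}) follows.

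\emph{Step 3.} For each $t\in\{s,2s,\dots,1-s\}$ choose an integer $Z(t)$, comparable to $L^{9/2}$, such that
\[
 e(t)=\frac{c_*Q^2}{4L\,Z(t)^{2/3}}
\]
satisfies $|e(t)-1-t|\le CL^{-9/2}$. We claim that, for some such $t$ and some $t'\in\{t-s,t,t+s\}$,
\begin{equation}\label{eq:gap}
 |\cR(V_{t'}-e(t)L)-\cS(V_{t'})|>\tfrac1{40}\eta^8L^3 .
\end{equation}
Otherwise, by (\ref{eq:kink}), all second differences of $t\mapsto\cS(V_t)$ on this grid would be at most $-\frac1{10}\eta^8L^3$. Summing them gives
\[
 \cS(V_0)+\cS(V_1)-2\cS(V_{1/2})\le-\frac{\eta^8L^3}{40s^2}\le-c\eta^{-6}L^3 .
\]
For small $\eta_0$ this contradicts Step 1.

Take $t$ and $t'$ as in (\ref{eq:gap}). Put $Z=Z(t)$ and $b=2Z/Q$, and define $V$ by $2V(x)=b^2V_{t'}(bx)$. This potential has charge $Z$, and its nuclei lie in $\{|x|\le2\varrho/b\}\subset\{|x|\le Z^{-1/2}\}$. Moreover $c_*Z^{4/3}=b^2e(t)L$. By (\ref{eq:scale}) and Lemma~\ref{lm:small},
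\[
 |\Err(V)|\ge\tfrac1{40}\eta^8b^2L^3-CZ^{16/9-1/900}.
\]
Here $b^2L^3$ is comparable to $Z^{16/9}$. For large $L$, the factor $Z^{-1/900}\le CL^{-1/200}$ is much smaller than $\eta^8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
For (a), combine Lemma~\ref{lm:shell} with Lemma~\ref{lm:kepler} below. For (b), combine it with Lemma~\ref{lm:beams}, and pass to a subsequence on which the number of nuclei is constant.
\end{proof}

\appendix
\section{Appendix: A Kepler shell in a cage of nuclei}

In the appendices constants may depend on all fixed data. Let $(r,\varphi,x_3)$ be cylindrical coordinates. Let $\Gamma$ be the circle $\{r=1,\ x_3=0\}$, and let $\Gamma_a$ be the closed tube of radius $a$ around it.

\begin{lemma}[Cage]\label{lm:cage}
Let $v$ be positive and harmonic near $\Gamma$. Then there are $a,c_0>0$ and Coulomb potentials $v_n$ of charge $c_0$, with at most $Cn^2$ nuclei, all in $\Gamma_1\setminus\Gamma_{2a}$, such that $|v_n-v|\le C2^{-n}$ on $\Gamma_a$.
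\end{lemma}

\begin{proof}
Let $v$ be positive and harmonic near $\Gamma_b$, with $b<1$. Let $G$ be the potential of the uniform unit charge on $\Gamma$, and choose $c_0$ such that $c_0G<v$ on $\partial\Gamma_b$. Consider the function which equals $\min\{v,c_0G\}$ in $\Gamma_b$ and $c_0G$ outside. It is superharmonic. By the Riesz decomposition theorem, it is the potential of a positive measure of mass $c_0$ supported in $\Gamma_b$. Since $G\to\infty$ at $\Gamma$, it equals $v$ near some tube $\Gamma_{3a}$.

Split the support of the measure into finitely many pieces of diameter at most $a$. By Carath\'eodory's theorem, the measure on each piece can be replaced by at most $(n+1)^2+1$ positive point masses in the closure of the piece, without changing the integrals of the harmonic polynomials of degree at most $n$. The pieces are at distance at least $2a$ from $\Gamma_a$. By the multipole expansion, the potential on $\Gamma_a$ changes by at most $C2^{-n}$.
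\end{proof}

We apply this to $K(x)=2/|x|-1$, for which $\Gamma$ is a Kepler orbit at energy zero.

\begin{lemma}[Shells of fixed weight]\label{lm:kepler}
There is $\eta>0$ such that, along a sequence $L\to\infty$, some Coulomb potential of charge $L^2$ with $O((\log L)^2)$ nuclei has a shell of weight $\eta$.
\end{lemma}

\begin{proof}
Let $l$ be a large integer. Take $v=K$ in Lemma~\ref{lm:cage}, and put $V^0=l^2v_n$ and $L^2=c_0l^2$. Choose $n=O(\log l)$ such that $|V^0-l^2K|\le1$ on $\Gamma_a$. We have
\[
 r^{-2}-K=(r^{-2}-|x|^{-2})+(|x|^{-1}-1)^2\ge c(1+r^{-2})\qquad\text{outside }\Gamma_{a/4}.
\]
So there is $\beta>0$ with $(1-\beta)^3r^{-2}-K\ge c$ outside $\Gamma_{a/4}$.

The kernel of $-\Delta-l^2K$ is the $l$-th hydrogen shell. For $0\le m<l$ it contains $l-m$ orthonormal functions with angular momentum $m$ about the axis. Let $u_i$ be those with $m\ge(1-\beta)l$. There are at least $cl^2$ of them.

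Let $\xi$ be smooth and axially symmetric, equal to $0$ on $\Gamma_{a/4}$ and to $1$ outside $\Gamma_{a/2}$. Then
\[
 \beta\|\nabla(\xi u_i)\|^2+cl^2\|\xi u_i\|^2\le\langle\xi u_i,(-\Delta-l^2K)\xi u_i\rangle=\|u_i\nabla\xi\|^2\le C .
\]
Let $0\le\theta\le1$ be smooth, supported in $\Gamma_a$ and equal to $1$ near $\Gamma_{a/2}$. It follows that $\|\theta u_i\|\ge1/2$ and $\|(-\Delta-V^0)\theta u_i\|\le C$. The operator $B=\sum_i|\theta u_i\rangle\langle\theta u_i|$ has the required properties.
\end{proof}

\section{Appendix: Shells with a fixed number of nuclei}

We now construct a finite set of nuclei with a closed orbit which is degenerate to a prescribed order. Changing the jet of a return map by perturbations along the orbit is the method of Klingenberg and Takens \cite{KT}, adapted to potentials by Carballo and Miranda \cite{CM}. Here the perturbations must be harmonic, and in the end they must come from positive point charges.

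Put $y=(r-1,x_3)$ and $\zeta=y_1+iy_2$. Consider the zero energy trajectories of $|\xi|^2-v$ which follow $\Gamma$ in the positive direction. With $\varphi$ as time, they solve Hamilton's equations in $z=(y,p)\in\R^4$ for
\[
 \cH_v=-r\sqrt{v-|p|^2}.
\]
Let $\cP_v$ be the flow from $\varphi=0$ to $\varphi=2\pi$. Taylor expansion gives $\cH_K=-1+\frac12|z|^2+O(|z|^3)$.

For $j\ge1$ and a complex trigonometric polynomial $a(\varphi)$ there is a harmonic function near $\Gamma$, real linear in $a$, of the form
\[
 u_{j,a}=\re(a(\varphi)\zeta^j)+O(|y|^{j+1}).
\]
Indeed, $r^{-1/2}e^{im\varphi}f(y)$ is harmonic if $\Delta_yf=(m^2-\frac14)r^{-2}f$. The Cauchy-Kovalevskaya theorem gives a solution with the same Cauchy data as $\zeta^j$ on $y_1=0$, and this solution is $\zeta^j+O(|y|^{j+2})$. If $v=1$ on $\Gamma$, adding $u_{j,a}$ to $v$ changes $\cH_v$ by $-\frac12\re(a\zeta^j)+O(|z|^{j+1})$.

\begin{lemma}[A degenerate orbit]\label{lm:orbit}
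For every $k\ge2$ there are a Coulomb potential $v$ with nuclei in $\{|x|\le2\}$ and a symplectic matrix $\mathsf M$ of finite order such that
\[
 \cP_v(z)=\mathsf Mz+O(|z|^{k+1}).
\]
The closed orbit through $z=0$ lies in the interior of a tube around $\Gamma$ which contains no nuclei.
\end{lemma}

\begin{proof}
\emph{Step 1: the linear flow.} For $a\in L^1(0,2\pi)$ let $\Phi_\varphi\in Sp(4,\R)$ be the flow of $\frac12|z|^2-\frac12\re(a(\varphi)\zeta^2)$. The complex linear forms $\zeta_\varphi=\zeta\circ\Phi_\varphi$ trace a curve in $\C^4$. Call $a$ \emph{good} if no nonzero homogeneous polynomial of degree $k+1$ vanishes on this curve.

We construct a good step function. Put $\varpi=p_1+ip_2$, and consider the complex Lie algebra generated by the Hamiltonians with constant $a$. It contains $|z|^2$, $\zeta^2$ and $\bar\zeta^2$. Brackets with $|z|^2$ give $\zeta\varpi$, $\varpi^2$ and their conjugates. The brackets $\{\zeta^2,\bar\varpi^2\}$ and $\{\zeta^2,\bar\zeta\bar\varpi\}$ give $\zeta\bar\varpi$ and $|\zeta|^2$. So all quadratic forms occur, and the flows with constant $a$ generate $Sp(4,\R)$.

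Suppose that $a$ has been defined on $[0,\varphi_0]$ with $\varphi_0<2\pi$, and that a polynomial $F\ne0$ vanishes on the curve so far. The group $Sp(4,\R)$ is Zariski dense in $Sp(4,\C)$, which acts transitively on $\C^4\setminus\{0\}$. Hence $F(\zeta\circ g\Phi_{\varphi_0})\ne0$ for some finite product $g$ of flows with constant $a$. This expression is analytic in the flow times, so they can be taken positive and arbitrarily small. Extending $a$ accordingly lowers the dimension of the space of such $F$. After finitely many steps $a$ is good.

Goodness means that a determinant, formed from finitely many points of the curve, is nonzero. The determinant is continuous in $a\in L^1$ and analytic along real lines. So there is a good trigonometric polynomial. On the line joining it to the constant $\frac12$ there are good ones arbitrarily close to $\frac12$. For $a=\frac12$ the frequencies are $\sqrt{1/2}$ and $\sqrt{3/2}$, and $\Phi_{2\pi}$ has four distinct eigenvalues on the unit circle. This property is open in $Sp(4,\R)$. We fix a good trigonometric polynomial $a$ which has it.

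\emph{Step 2: a harmonic potential.} Let $1\le j\le k+1$. By goodness, no nonzero linear functional on the homogeneous polynomials of degree $j$ annihilates all the $\zeta_\varphi^j$. Hence, as $b$ runs through the trigonometric polynomials,
\[
 G_{j,b}=-\tfrac12\re\int_0^{2\pi}b(\varphi)\zeta_\varphi^j\,d\varphi
\]
runs through all real homogeneous polynomials of degree $j$ in $z$.

Write $X_G$ for the Hamiltonian vector field of $G$. By Duhamel's formula, the derivative of $a\mapsto\Phi_{2\pi}$ in the direction $b$ is $\Phi_{2\pi}X_{G_{2,b}}$. So this map is a submersion. The matrix $\Phi_{2\pi}$ is conjugate to a product of two rotations, and is thus a limit of symplectic matrices of finite order. After a small change of $a$, which keeps it good, $\mathsf M=\Phi_{2\pi}$ has finite order.

Start from $K+u_{2,a}$, and take $j=3,\dots,k+1$ in turn. Suppose that
\[
 \cP(z)=\mathsf M(z+X(z))+O(|z|^j),
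\]
with $X$ homogeneous of degree $j-1$. Since $\cP$ is symplectic, $X$ is Hamiltonian. Adding $u_{j,b}$ to the potential leaves the terms of lower degree unchanged. By Duhamel's formula it adds exactly $X_{G_{j,b}}$ to $X$. So we can make $X=0$. We arrive at a harmonic $v_*$, equal to $1$ on $\Gamma$, with $\cP_{v_*}(z)=\mathsf Mz+O(|z|^{k+1})$.

\emph{Step 3: point charges.} Let $\mathcal J$ be the manifold of $k$-jets at $0$ of local symplectic maps, with arbitrary value at $0$. Let $d$ be its dimension. Its tangent space at the jet of $\cP_{v_*}$ consists of the jets of $d\cP_{v_*}X_G$, where $G$ is a polynomial of degree at most $k+1$ without constant term.

The derivative of $\cP_v$ at $v_*$ in the direction $u_{j,b}$ corresponds to $G=G_{j,b}+O(|z|^{j+1})$. For $1\le j\le k+1$ these directions span the tangent space. So there are harmonic functions $u_1,\dots,u_d$ such that the map from $\tau\in\R^d$ to the jet of $\cP_{v_*+\sum\tau_iu_i}$ is a diffeomorphism near $\tau=0$.

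For small $\delta>0$, apply Lemma~\ref{lm:cage} to the $2d$ functions $v_*\pm\delta u_i$. This gives Coulomb potentials $v_n^{i,\pm}$. For $|\tau_i|<\delta/d$,
\[
 v_{n,\tau}=\frac1{2d}\sum_{i,\pm}\Big(1\pm\frac{d\,\tau_i}\delta\Big)v_n^{i,\pm}
\]
is a Coulomb potential. As $n\to\infty$ it converges to $v_*+\sum\tau_iu_i$, with all derivatives, in a fixed tube. The corresponding maps into $\mathcal J$ converge in $C^1$. By the inverse function theorem, for large $n$ there is a small $\tau$ for which $\cP_{v_{n,\tau}}$ has the same $k$-jet as $\mathsf M$.
\end{proof}

\begin{lemma}[Shells from Gaussian beams]\label{lm:beams}
For every $0<\e<1/4$ there is $M$ such that, along a sequence $L\to\infty$, some Coulomb potential of charge $L^2$ with $M$ nuclei has a shell of weight $L^{-9\e}$.
\end{lemma}

\begin{proof}
Take $v$ and $\mathsf M$ from Lemma~\ref{lm:orbit} with $k\ge3/\e$, and let $q$ be the order of $\mathsf M$. Put $V^0=l^2v$ for large real $l$. Then $L$ is a fixed multiple of $l$.

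We use the standard Gaussian beams (see \cite{Ral}), on a fixed bounded interval of $\varphi\in\R$. For small $z$ let $(y_z(\varphi),p_z(\varphi))$ be the trajectory starting at $z$. Its action is
\[
 A_z(\varphi)=\int_0^\varphi(p_z\cdot\dot y_z-\cH_v)\,d\varphi' .
\]
Let $(\mathsf Y,\mathsf P)$ be the matrix solution of the linearized equations with initial value $(I,iI)$. Then $\Omega=\mathsf P\mathsf Y^{-1}$ is symmetric and $\im\Omega\ge c$. Put
\begin{gather*}
 \Theta=A_z+p_z\cdot(y-y_z)+\tfrac12(y-y_z)\cdot\Omega(y-y_z),\\
 \alpha=(\det\mathsf Y)^{-1/2}\big(v(\varphi,y_z)-|p_z|^2\big)^{-1/4},\qquad
 w_z=l^{1/2}\alpha\,e^{il\Theta}.
\end{gather*}
The eikonal equation $(\nabla\Theta)^2=v$ holds up to $O(|y-y_z|^3)$. The transport equation ${\rm div}(\alpha^2\nabla\Theta)=0$ holds up to $O(|y-y_z|)$. Since the beam has width $l^{-1/2}$,
\[
 \|(-\Delta-l^2v)w_z\|\le Cl^{1/2}
\]
in the tube, uniformly in $z$. The norm of $w_z$ on each cross section is comparable to $1$.

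Next we close the beams. We have $\cP_v^q(z)=z+O(|z|^{k+1})$. The differential of $z\mapsto A_z(2\pi q)$ is $(\cP_v^q)^*(p\,dy)-p\,dy=O(|z|^k)$. So the shift $\varphi\mapsto\varphi+2\pi q$ has the following effect, up to errors $O(|z|^k)$. It leaves $y_z$, $p_z$ and $\Omega$ unchanged. It adds $A_0(2\pi q)>0$ to $A_z$. It multiplies $\alpha$ by a sign which does not depend on $z$.

Let $l\to\infty$ along the sequence on which $e^{ilA_0(2\pi q)}$ equals this sign. For $|z|\le2l^{-\e}$ we have $l|z|^k\le Cl^{-2}$. Thus the shift changes $w_z$ by $O(l^{-1})$ in $H^1$. Choose $\omega\in C_0^\infty(\R)$ with $\sum_n\omega(\varphi+2\pi qn)=1$, and a cutoff $\theta(y)$ in the tube which equals $1$ near the closed orbit. Then
\[
 f_z(\varphi,y)=\theta(y)\sum_{n\in\mathbb Z}(\omega w_z)(\varphi+2\pi n,y)
\]
is a smooth function on $\R^3$. It satisfies $\|(-\Delta-V^0)f_z\|\le Cl^{1/2}$, because the terms with derivatives of $\omega$ cancel up to $O(l^{-1})$.

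Finally we select almost orthogonal beams. Choose a unit vector $z_0$ such that the points $\mathsf M^nz_0$, $0\le n<q$, are distinct. Let $z$ run through a lattice of spacing $l^{\e-1/2}$ in a ball of radius $cl^{-\e}$ about $l^{-\e}z_0$. There are at least $cl^{2-8\e}$ such points.

Compare the $n$-th summand of $f_z$ with the $n'$-th summand of $f_{z'}$. Unless $z=z'$ and $n\equiv n'$ modulo $q$, their phase space centers on each cross section are at distance at least $cl^{\e-1/2}$. Gaussians of width $l^{-1/2}$ with such centers have inner product $O(l^{-\infty})$. Hence the Gram matrix of the $f_z$ is diagonal up to $O(l^{-\infty})$, with diagonal entries comparable to $1$. For small $c$, the operator $B=c\sum_z|f_z\rangle\langle f_z|$ therefore satisfies
\[
 0\le B\le1,\qquad\Tr B\ge cl^{2-8\e},\qquad\|(-\Delta-V^0)B\|_{\rm tr}\le Cl^{1/2}\Tr B .
\]
For large $l$ this is a shell of weight $L^{-9\e}$.
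\end{proof}

\end{document}
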